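\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{booktabs}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
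\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{An area--dinv involution on rigged sequences and the sections of all line bundles on Hilbert schemes of toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a rule that moves $n$ lattice points in the plane as a direction turns, and we use its orbits to count the global sections of every line bundle on the Hilbert scheme of $n$ points on any smooth projective toric surface. For the plane and the Hirzebruch surfaces the count is a subtraction-free sum of products of binomial coefficients. This proves a conjecture of Cavey~\cite{Cavey22} on Newton--Okounkov bodies and determines the effective cones for all $n$. A quarter turn of the rule gives an involution interchanging area and dinv on a basis of $A^m$, the module whose minimal generators are counted by the higher $q,t$-Catalan polynomial. It makes no use of the involution principle. An eighth of a turn leads to a decomposition of this basis into symmetric strings in every degree.
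\end{abstract}

\section*{Introduction}

Let $A$ be the space of polynomials in $x_1,y_1,\ldots,x_n,y_n$ that alternate under permutations of the pairs $(x_i,y_i)$, and let $A^m$ be the span of the products of $m$ of them. The higher $q,t$-Catalan polynomial counts the minimal generators of $A^m$ over the invariants~\cite{Haiman98,Haiman02}. The whole of $A^m$ has a basis indexed by multisets of $n$ pairs $(a_i,r_i)$ of nonnegative integers~\cite{Cavey22}, which we call rigged sequences, and the bidegree is given by
\[
 \area=\sum_i a_i,\qquad
 \dinv=\sum_{i<j}\max(m-|a_i-a_j|,0)+\sum_i r_i.
\]
We draw a rigged sequence as a set of $n$ lattice points and let a direction turn. Each time the direction passes a primitive vector $u$, points on nearby lattice lines parallel to $u$ push one another along those lines. We prove that the motion always closes up into a finite \emph{orbit}. Our main theorem is that, for a smooth projective toric surface $S$, a torus-invariant divisor $D$ with polygon $\Pi_D$, and $m\ge1$,
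\[
 h^0\bigl(S^{[n]},D_n\otimes\cO(m)\bigr)=\#\{\text{orbits lying in }\Pi_D\}.
\]
The line bundle need not be nef or big. The only line bundles not covered are those with $m\le0$, whose sections are symmetric or exterior powers of $H^0(S,D)$.

In Section~1 we define rigged sequences, orbits, and the quarter turn. In Section~2 we identify rigged sequences with initial exponents of Laurent polynomials. Section~3 contains the key step: by working modulo large primes, we show that among the polynomials with a given initial exponent there is one whose Newton polytope lies inside all the others. In Section~4 we find the orbit among the vertices of this polytope and deduce the involution (Theorem~\ref{thm:involution}). In Section~5 we count the orbits in a polygon and obtain the string decomposition (Theorem~\ref{thm:strings}). In Section~6 we prove the main theorem (Theorem~\ref{thm:hilb}), describe the effective cones (Corollary~\ref{cor:hirzebruch}), and prove Cavey's conjecture (Corollary~\ref{cor:cavey}).

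Our starting point is the paper of Hawkes~\cite{Hawkes26a}, which constructs area--dinv involutions on large families of Dyck paths and gives a string formula for the $q,t$-Catalan polynomial through deficit $3n-15$. Bijections on all Dyck paths have since been found by Hawkes~\cite{Hawkes26b} and by Baek, Hwang, La, and Yang~\cite{BHLY26}, in both cases by Garsia--Milne cancellation. One would still like a direct involution and strings in all degrees. We obtain both for $A^m$, where they have content once $m\ge2$. We do not obtain them for Dyck paths; Remark~\ref{rem:dyck} explains the obstacle.

On the geometric side, Cavey~\cite{Cavey22} found the initial exponents of $A^m$, derived an upper bound for the Newton--Okounkov bodies of $S^{[n]}$, and conjectured that the bound is exact for $\PP^2$, $\PP^1\times\PP^1$, and the Hirzebruch surfaces. Ample line bundles over Hirzebruch surfaces are treated in~\cite{Cavey24}, and nested Hilbert schemes of the affine plane in~\cite{CGOT25}. The effective cone of $(\PP^2)^{[n]}$ was determined by Huizenga~\cite{Huizenga16}. For Hirzebruch surfaces it was known, to our knowledge, only for special $n$~\cite{BertramCoskun13,Ryan18}.

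Several ideas are borrowed. Loehr and Warrington~\cite{LoehrWarrington09} built a bijection by passing through the rational slopes in order. The map $\varphi$ of Section~3 is the standard Frobenius splitting of a torus, and Lemma~\ref{lem:split} is an elementary form of the splitting of Hilbert schemes due to Kumar and Thomsen~\cite{KumarThomsen01}. Knutson~\cite{Knutson09} used splittings to control initial ideals. Our basis is an analog of greedy bases~\cite{LLZ14} and of valuatively independent bases~\cite{CMMM25,BlumLiu26}, although we use no results about these. The words ``rigging'' and ``vacancy'' are taken from~\cite{KR88}.

\section{Rigged sequences and orbits}
\subsection{Definitions}

Fix positive integers $n$ and $m$, and put $\delta(k)=\max(m-|k|,0)$.

\begin{definition}
A \emph{rigged sequence} is a list $R=((a_1,r_1),\ldots,(a_n,r_n))$ of pairs of integers in weakly increasing lexicographic order. The $a_i$ are its \emph{levels} and the $r_i$ its \emph{riggings}. It is \emph{nonnegative} if all levels and riggings are.
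\end{definition}

\begin{definition}
For a weakly increasing sequence $a=(a_1,\ldots,a_n)$, put
\[
 Q(a)=\sum_{i<j}\delta(a_j-a_i),\qquad \nu_i(a)=\sum_{j\ne i}\delta(a_j-a_i).
\]
The \emph{area} and \emph{dinv} of a rigged sequence are
\[
 \area(R)=\sum_i a_i,\qquad \dinv(R)=Q(a)+\sum_i r_i.
\]
\end{definition}

The number $Q(a)$ is the usual dinv of the word $a$ when $m=1$, and its higher dinv~\cite{Loehr05} in general.

\begin{definition}
A \emph{configuration} is a set of $n$ points of $\ZZ^2$. Its \emph{weight} is the sum of its points. It is \emph{separated} if any two of its points with the same first coordinate are at distance at least $m$.
\end{definition}

\paragraph{The configuration of a rigged sequence.}
Given $R$, put
\[
 p_j=(a_j,b_j),\qquad b_j=r_j+\sum_{i<j}\delta(a_j-a_i).
\]
Write $\bp(R)=(p_1,\ldots,p_n)$ and $X(R)=\{p_1,\ldots,p_n\}$. When $a_j=a_{j+1}$ we have $b_{j+1}-b_j=r_{j+1}-r_j+m$. Hence $R\mapsto X(R)$ is a bijection from rigged sequences to separated configurations. To invert it, sort the points lexicographically and solve for the $r_j$. The weight of $X(R)$ is $(\area(R),\dinv(R))$.

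\begin{definition}
For $u=(u_1,u_2)\in\RR^2$, the \emph{height} of $p=(a,b)$ is $\hgt_u(p)=au_2-bu_1$. If $u$ is a primitive integer vector, the \emph{shear} $\sigma_u$ acts on a configuration $X$ by simultaneously replacing each $p\in X$ with
\[
 p+\Biggl(\ \sum_{\substack{p'\in X\\ \hgt_u(p')<\hgt_u(p)}}\delta\bigl(\hgt_u(p-p')\bigr)
 \ -\sum_{\substack{p'\in X\\ \hgt_u(p')>\hgt_u(p)}}\delta\bigl(\hgt_u(p-p')\bigr)\Biggr)u.
\]
\end{definition}

No height changes, and points of equal height move together, so the result is a configuration. Two points push each other by opposite vectors, so the weight is preserved. For $g\in\mathrm{SL}_2(\ZZ)$ we have
\begin{equation}\label{eq:equivariance}
 \hgt_{gu}(gp)=\hgt_u(p),\qquad \sigma_{gu}(gX)=g\,\sigma_u(X).
\end{equation}

\begin{definition}\label{def:orbit}
An \emph{orbit} assigns configurations $X_u^-$ and $X_u^+$ to every primitive vector $u$, subject to the following conditions.
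\begin{enumerate}
\item[(i)] $X_u^+=\sigma_u(X_u^-)$ for every $u$.
\item[(ii)] There is a finite nonempty set of primitive vectors such that, whenever $v,w$ are consecutive members in counterclockwise order, $X_v^+=X_u^-=X_u^+=X_w^-$ for all $u$ strictly between them.
\end{enumerate}
The \emph{start} of the orbit is $X^+_{(0,1)}$, and its \emph{weight} is the common weight of its configurations. The orbit \emph{lies in} $\Pi\subseteq\RR^2$ if all its configurations do.
\end{definition}

By \eqref{eq:equivariance}, the group $\mathrm{SL}_2(\ZZ)$ acts on orbits.

\begin{lemma}\label{lem:orbit}
An orbit is determined by its start, and its start is separated. If an orbit of weight $(\alpha,\beta)$ lies in $\RR_{\ge0}^2$, then $X_u^+=X_u^-$ unless $|u_1|\le\alpha$ and $|u_2|\le\beta$.
\end{lemma}

\begin{proof}
Condition (ii) remains true when the finite set is enlarged. Given two orbits with the same start, we may therefore use one set for both and include $(0,1)$ in it. Going once around the circle, (i) and (ii) show that the orbits agree.

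Let $X$ be the start and let $u=(-1,k)$ with $k$ large. Then $\sigma_u(X)=X$ by (ii). The heights $ka+b$ of the points of $X$ are distinct, so every point is fixed. Points in different columns differ in height by at least $m$. If $X$ is not separated, take, in some column, the highest point having another point at distance less than $m$ below it. It has no such point above it, so it moves, a contradiction.

For the last statement, all points of the orbit lie in $[0,\alpha]\times[0,\beta]$, and a point that moves does so by a nonzero integer multiple of $u$.
\end{proof}

We will prove in Theorem~\ref{thm:orbit} that every separated configuration starts an orbit.

\subsection{The quarter turn}

\paragraph{The map $\mathcal I$.}
Let $R$ be nonnegative. List in increasing order the reduced fractions $c/d$ with $1\le c\le\area(R)$ and $1\le d\le\dinv(R)$. Starting from $X(R)$, apply the shears $\sigma_{(-c,d)}$ in this order. Finally, exchange the two coordinates of every point. We will show that the result is separated, and we let $\mathcal I(R)$ be its rigged sequence.

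\begin{example}\label{ex:turn}
Take $m=2$ and $R=((0,3),(1,0),(2,0))$, which has area $3$ and dinv $5$. Then $X(R)=\{(0,3),(1,1),(2,1)\}$. At the fraction $c/d$ the height of $(a,b)$ is $da+cb$, and two points push each other exactly when their heights differ by one. This happens three times.
\begin{center}
\begin{tabular}{ccc}
\toprule
$c/d$ & Heights & Configuration after the shear\\
\midrule
$1/3$ & $3,4,7$ & $\{(1,0),(0,4),(2,1)\}$\\
$1/2$ & $2,4,5$ & $\{(1,0),(1,2),(1,3)\}$\\
$1$   & $1,3,4$ & $\{(1,0),(2,1),(0,4)\}$\\
\bottomrule
\end{tabular}
\end{center}
Exchanging coordinates gives $\{(0,1),(1,2),(4,0)\}$. Hence $\mathcal I(R)=((0,1),(1,1),(4,0))$, which has area $5$ and dinv $3$.
\end{example}

\section{Initial exponents}

The description of the initial exponents in Corollary~\ref{cor:initial} is due to Cavey~\cite{Cavey22}. We give a proof because we need the more precise Lemma~\ref{lem:lift}.

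\subsection{Definitions}

We work with Laurent polynomials in $x_1,y_1,\ldots,x_n,y_n$. For $\bp=(p_1,\ldots,p_n)\in(\ZZ^2)^n$ with $p_i=(a_i,b_i)$, write $z^{\bp}=x^ay^b=\prod_ix_i^{a_i}y_i^{b_i}$. We call $a$ the \emph{$x$-exponent} of this monomial. Let $I_{ij}$ be the ideal $(x_i-x_j,\,y_i-y_j)$.

\begin{definition}
For a field $K$, let $\cA_m(K)$ be the space of Laurent polynomials $f$ over $K$ such that, for all $i<j$, we have $f\in I_{ij}^m$ and the transposition $(i\,j)$ sends $f$ to $(-1)^mf$. Put $\cA_m=\cA_m(\QQ)$.
\end{definition}

These spaces are bigraded, and $\cA_m(K)\cA_{m'}(K)\subseteq\cA_{m+m'}(K)$. Over $\QQ$, every alternating $f$ lies in $\cA_1$, because $2f=f-(i\,j)f\in I_{ij}$. The group $\mathrm{GL}_2(\ZZ)$ acts on exponents by $g\bp=(gp_1,\ldots,gp_n)$. This action comes from automorphisms of the two-dimensional torus, so it preserves each $I_{ij}$ and hence $\cA_m$.

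To test whether $f\in I_{ij}^m$, substitute $x_i=x_j(1+\xi)$ and $y_i=y_j(1+\eta)$, expand in $\xi$ and $\eta$, and check that the terms of degree less than $m$ vanish. Thus $\cA_m(K)$ is cut out by linear equations on the coefficients of $f$, and these equations have integer coefficients that do not depend on $K$.

\begin{definition}
A \emph{term order} is a total order on $(\ZZ^2)^n$ compatible with addition. The \emph{initial exponent} $\init(f)$ of $f\ne0$ is the least element of its support. Unless another order is named, we compare the vectors $(a_1,\ldots,a_n,b_1,\ldots,b_n)$ lexicographically.
\end{definition}

\begin{definition}
Let $a$ be weakly increasing. A vector in $\RR^n$ is \emph{dominated by $a$} if, for every $k$, any $k$ of its entries have sum at least $a_1+\cdots+a_k$, with equality for $k=n$.
\end{definition}

The vectors dominated by $a$ form a convex set, and $a$ is its lexicographically least member. Write $S_a$ for the stabilizer of $a$ in $S_n$, and put
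\[
 V_a=\prod_{i<j}(y_j-y_i)^{\delta(a_j-a_i)}.
\]
Each $w\in S_a$ multiplies $V_a$ by $\sgn(w)^m$, as one checks on adjacent transpositions. For a rigged sequence $R$ with levels $a$ and riggings $r$, let $M_R$ be the sum of the distinct monomials in the $S_a$-orbit of $y^r$.

\subsection{Division and lifting}

\begin{lemma}\label{lem:divide}
Let $a$ be the lexicographically least $x$-exponent of a nonzero $f\in\cA_m$. Then $a$ is weakly increasing, and the coefficient of $x^a$ in $f$ is $V_as$ for an $S_a$-invariant Laurent polynomial $s$ in the $y$ variables.
\end{lemma}

\begin{proof}
The support of $f$ is stable under $S_n$, so $a$ is weakly increasing. Fix $i<j$. Let $g$ consist of the terms of $f$ in which $x_k$ has exponent $a_k$ for all $k\ne i,j$ and the exponents of $x_i$ and $x_j$ sum to $a_i+a_j$. The ideal $I_{ij}^m$ is homogeneous for these gradings, so it contains $g$.

By the choice of $a$, every exponent of $x_i$ in $g$ is at least $a_i$. By symmetry, so is every exponent of $x_j$. Hence the exponents of $x_i$ lie in $[a_i,a_j]$, and we can write
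\[
 g=x^a\sum_{k=0}^{a_j-a_i}G_k(y)\,(x_i/x_j-1)^k.
\]
Since $g\in I_{ij}^m$, each $G_k$ is divisible by $(y_j-y_i)^{\delta(k)}$. The coefficient of $x^a$ is $\sum_k(-1)^kG_k$, so it is divisible by $(y_j-y_i)^{\delta(a_j-a_i)}$. These factors are coprime for different pairs, so the coefficient has the form $V_as$. Both it and $V_a$ transform under $S_a$ by $\sgn^m$, so $s$ is invariant.
\end{proof}

\begin{lemma}\label{lem:lift}
For every rigged sequence $R$, with levels $a$ and riggings $r$, there is an $f_R\in\cA_m$ with the following properties.
\begin{enumerate}
\item[(a)] Every $x$-exponent of $f_R$ is dominated by $a$.
\item[(b)] The coefficient of $x^a$ in $f_R$ is $V_aM_R$.
\item[(c)] Every exponent of a variable $y_j$ in $f_R$ is at least $\min_ir_i$.
\end{enumerate}
If $R$ is nonnegative, then $f_R$ may be taken in $A^m$.
\end{lemma}

\begin{proof}
Multiplying by a power of $y_1\cdots y_n$ reduces us to the case $\min_ir_i=0$. For $0\le c<m$, put
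\[
 a^{(c)}_i=\Bigl\lfloor\frac{a_i+c}{m}\Bigr\rfloor.
\]
The sequences $a^{(c)}$ are weakly increasing and sum to $a$. For $i<j$, we have $a_i^{(c)}=a_j^{(c)}$ for exactly $\delta(a_j-a_i)$ values of $c$.

For each $c$, choose a polynomial $s_c$ in the $y$ variables that is invariant under $S_{a^{(c)}}$, and form the alternating Laurent polynomial
\[
 f_c=\sum_{w\in S_n/S_{a^{(c)}}}\sgn(w)\,
 w\Biggl(x^{a^{(c)}}s_c\prod_{\substack{i<j\\a_i^{(c)}=a_j^{(c)}}}(y_j-y_i)\Biggr).
\]
The product $f_0\cdots f_{m-1}$ lies in $\cA_m$ and satisfies (c). It lies in $A^m$ if $a_1\ge0$. Each of its $x$-exponents is a sum of rearrangements of the $a^{(c)}$, so (a) holds. Comparing partial sums shows that such a sum equals $a$ only when every summand is weakly increasing. Hence the coefficient of $x^a$ in the product is $V_as_0\cdots s_{m-1}$.

It remains to show that $M_R$ is a linear combination of products $s_0\cdots s_{m-1}$. These products span a ring. For every integer $\alpha$, the set $\{i:\alpha-m<a_i\le\alpha\}$ is the set on which some $a^{(c)}$ takes a given value. The ring therefore contains all the power sums $\sum_{\alpha-m<a_i\le\alpha}y_i^k$. By induction on $\alpha$, starting at $a_1$, it contains all the power sums $\sum_{a_i=\alpha}y_i^k$. These generate the $S_a$-invariant polynomials over $\QQ$.
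\end{proof}

\begin{corollary}\label{cor:initial}
The initial exponents of the nonzero elements of $\cA_m$ are exactly the $\bp(R)$. The polynomials in $\cA_m$ form the space $A^m$, whose Hilbert series is $\sum q^{\area(R)}t^{\dinv(R)}$, summed over nonnegative $R$.
\end{corollary}

\begin{proof}
The least term of $V_a$ takes $y_j$ from every factor $y_j-y_i$. The least exponent $r$ of an $S_a$-invariant $s$ is weakly increasing within each level. So Lemma~\ref{lem:divide} shows that every initial exponent has the form $\bp(R)$, and Lemma~\ref{lem:lift} gives $\init(f_R)=\bp(R)$.

If $f$ is a polynomial then so is $s$, since no $y_i$ divides the polynomial $V_a$. Thus $R$ is nonnegative. Conversely, $f_R\in A^m$ for nonnegative $R$. So $A^m$ has the same initial exponents as the space of polynomials in $\cA_m$, which contains it. Both spaces have finite-dimensional bigraded pieces, and the dimension of a piece is the number of its initial exponents.
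\end{proof}

\section{Minimal elements}

Write $N(f)\subseteq(\RR^2)^n$ for the Newton polytope of $f$. A lattice point of $N(f)$ is a rational convex combination of points of the support. Consequently, for any term order, $\init(f)$ is the least lattice point of $N(f)$ and is a vertex.

The elements $f_R$ may have unnecessarily large Newton polytopes. In this section we show that two elements with the same initial exponent can be used to improve one another.

\subsection{A splitting}

Let $\ell$ be an odd prime. On Laurent polynomials over $\FF_\ell$, define
\[
 \varphi\Bigl(\sum_{\bp}c_{\bp}z^{\bp}\Bigr)=\sum_{\bp}c_{\ell\bp}\,z^{\bp}.
\]
This linear map commutes with $S_n$ and satisfies $\varphi(g^\ell h)=g\,\varphi(h)$.

\begin{lemma}\label{lem:split}
The map $\varphi$ sends $\cA_{\ell m}(\FF_\ell)$ into $\cA_m(\FF_\ell)$.
\end{lemma}

\begin{proof}
Let $f\in\cA_{\ell m}(\FF_\ell)$ and $h=\varphi(f)$. Since $\ell$ is odd, $(i\,j)h=(-1)^mh$. The ideal $I_{ij}^{\ell m}$ is generated by the products $(x_i-x_j)^c(y_i-y_j)^d$ with $c+d=\ell m$, and for these
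\[
 \lfloor c/\ell\rfloor+\lfloor d/\ell\rfloor\ge m-1.
\]
Pulling $\ell$th powers out of $\varphi$ therefore gives $h\in I_{ij}^{m-1}$.

The transposition $(i\,j)$ acts trivially modulo $I_{ij}$ and negates both generators of $I_{ij}$. It thus acts on $I_{ij}^{m-1}/I_{ij}^m$ by $(-1)^{m-1}$. It acts on $h$ by the opposite sign, so $2h\in I_{ij}^m$, and hence $h\in I_{ij}^m$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Fix a term order. Suppose that $f,g\in\cA_m$ have the same initial exponent $\bv$ and that $N(f)\not\subseteq N(g)$. Then some $h\in\cA_m$ has $\init(h)=\bv$ and $N(h)\subsetneq N(f)$.
\end{lemma}

\begin{proof}
Separate a point of $N(f)$ from $N(g)$. This gives a linear functional $\lambda$ whose minimum $\mu$ on $N(f)$ is smaller than its minimum on $N(g)$. Let $\Lambda$ be the set of lattice points $\bp\in N(f)$ with $\lambda(\bp)>\mu$. Consider the following conditions on $h$:
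\begin{equation}\label{eq:system}
 h\in\cA_m(K),\qquad h\text{ is supported on }\Lambda,\qquad\text{the coefficient of $z^{\bv}$ in $h$ is }1.
\end{equation}
They form a finite system of linear equations with integer coefficients independent of $K$. A solution over $\QQ$ proves the lemma.

Clear denominators in $f$ and $g$. Let $\ell$ be an odd prime dividing neither of their initial coefficients, reduce modulo $\ell$, and put
\[
 h_\ell=\varphi(f^{\ell-1}g).
\]
By Lemma~\ref{lem:split}, $h_\ell\in\cA_m(\FF_\ell)$. The initial exponent of $f^{\ell-1}g$ is $\ell\bv$, so $z^{\bv}$ occurs in $h_\ell$. Every exponent of $h_\ell$ has the form
\[
 \bp=\Bigl(1-\frac1\ell\Bigr)\bp'+\frac1\ell\,\bp'',\qquad \bp'\in N(f),\quad\bp''\in N(g).
\]
In particular, $\lambda(\bp)>\mu$. Also, the distance from $\bp$ to $N(f)$ is at most $1/\ell$ times the diameter of $N(f)\cup N(g)$. The lattice points outside $N(f)$ stay a fixed positive distance from it, so $\bp\in N(f)$ once $\ell$ is large.

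Thus a scalar multiple of $h_\ell$ solves \eqref{eq:system} over $\FF_\ell$ for every large prime $\ell$. If there were no solution over $\QQ$, an integer combination of the equations would read $0=c$ with $c\ne0$. There would then be no solution modulo any prime not dividing $c$, a contradiction.
\end{proof}

\subsection{A basis}

\begin{definition}
A nonzero $f\in\cA_m$ is \emph{minimal} for a term order if no $h\in\cA_m$ has $\init(h)=\init(f)$ and $N(h)\subsetneq N(f)$.
\end{definition}

A strictly decreasing chain of lattice polytopes is finite, so every initial exponent belongs to a minimal element. A minimal element is bihomogeneous: its component containing the initial term lies in $\cA_m$ and so must have the same Newton polytope.

\begin{lemma}\label{lem:minimal}
Let $f$ be minimal for a term order.
\begin{enumerate}
\item[(a)] If $g\in\cA_m$ has the same initial exponent as $f$, then $N(f)\subseteq N(g)$.
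\item[(b)] The element $f$ is minimal for every term order. In particular, $\mathrm{GL}_2(\ZZ)$ sends minimal elements to minimal elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from Lemma~\ref{lem:shrink}.

For (b), let $\bv$ and $\bv'$ be the initial exponents of $f$ for the given order and for a second one. Suppose that $h\in\cA_m$ has initial exponent $\bv'$ for the second order and that $N(h)\subsetneq N(f)$. If $z^{\bv}$ occurs in $h$, then $\bv$ is the initial exponent of $h$ for the first order, against the minimality of $f$. Otherwise, choose a scalar $c$ so that $z^{\bv'}$ does not occur in $f-ch$. This element has initial exponent $\bv$ for the first order. Its Newton polytope lies in $N(f)$ and misses the vertex $\bv'$, again a contradiction. The last statement holds because $\mathrm{GL}_2(\ZZ)$ permutes the term orders.
\end{proof}

For each rigged sequence $R$, choose a minimal element $\theta_R$ with $\init(\theta_R)=\bp(R)$, and put $N_R=N(\theta_R)$. By Lemma~\ref{lem:minimal}(a), $N_R$ depends only on $R$. By Corollary~\ref{cor:initial}, the Newton polytope of every minimal element is some $N_R$.

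\begin{theorem}\label{thm:basis}
Let $C\subseteq(\RR^2)^n$ be convex. The $\theta_R$ with $N_R\subseteq C$ form a basis of the space of elements of $\cA_m$ supported in $C$.
\end{theorem}

\begin{proof}
They are independent because their initial exponents are distinct. Let $f\ne0$ be supported in $C$ and write $\init(f)=\bp(R)$. Then $N_R\subseteq N(f)\subseteq C$ by Lemma~\ref{lem:minimal}(a). Subtracting a multiple of $\theta_R$ removes the initial term of $f$ and keeps the support inside $N(f)$. Since $N(f)$ has finitely many lattice points, repeating this step eventually gives zero.
\end{proof}

\section{Bijection}

We now read the orbit of $R$ from the polytope $N_R$. The rule that results involves neither $\theta_R$ nor any prime.

\subsection{Faces}

Let $\Pi_R\subseteq\RR^2$ be the projection of $N_R$ to one of the $n$ factors. The choice of factor does not matter, since $N_R$ is stable under $S_n$.

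\begin{lemma}\label{lem:face}
Let $R$ have levels $a$ and riggings $r$.
\begin{enumerate}
\item[(a)] Every $x$-exponent of $\theta_R$ is dominated by $a$.
\item[(b)] The coefficient of $x^a$ in $\theta_R$ has the same Newton polytope as $V_aM_R$.
\item[(c)] On $\Pi_R$, the first coordinate has range $[a_1,a_n]$ and the second has minimum $\min_ir_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $N_R\subseteq N(f_R)$, which gives (a). As $a$ is an extreme point of the set of vectors it dominates, the part of $N(f_R)$ lying over $a$ is $\{a\}\times N(V_aM_R)$. This gives one inclusion in (b). For the other, the coefficient of $x^a$ in $\theta_R$ is $V_as$ by Lemma~\ref{lem:divide}, where $s$ is $S_a$-invariant with initial monomial $y^r$. Every monomial of $M_R$ thus occurs in $s$, and
\[
 N(V_as)=N(V_a)+N(s)\supseteq N(V_a)+N(M_R)=N(V_aM_R).
\]

The first claim in (c) follows from (a). By Lemma~\ref{lem:lift}(c), the second coordinate is at least $\min_ir_i$ on $\Pi_R$. This value is attained by (b), because the least exponent of each $y_i$ in $V_a$ is zero.
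\end{proof}

\begin{theorem}\label{thm:orbit}
For every rigged sequence $R$ there is a unique orbit with start $X(R)$, and every orbit arises in this way. The convex hull of the points of this orbit is $\Pi_R$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:orbit}, only existence and the last statement need proof. For nonzero $u\in\RR^2$, let $F_u$ be the face of $N_R$ that minimizes
\begin{equation}\label{eq:functional}
 \lambda_u(\bp)=\sum_{j=1}^n(n+1-j)\hgt_u(p_j)=\hgt_u\Bigl(\sum_{j=1}^n(n+1-j)p_j\Bigr).
\end{equation}
The comparison between two vertices can change only when $u$ is parallel to a certain integer vector. Hence finitely many rational directions cut the circle of directions into open arcs on which $F_u$ is constant. For primitive $u$, let $F_u^-$ and $F_u^+$ be the faces obtained by turning $u$ slightly clockwise and slightly counterclockwise.

We claim that each $F_u^\pm$ is a single tuple whose entries form a configuration $X_u^\pm$, and that $X_u^+=\sigma_u(X_u^-)$.

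First take $u=(0,1)$. Then $\lambda_u$ is the sum of the partial sums of the $x$-exponent. By Lemma~\ref{lem:face},
\[
 F_u=\{a\}\times\bigl(N(V_a)+N(M_R)\bigr).
\]
The height of $(\alpha,\beta)$ in the direction $(\mp\varepsilon,1)$ is $\alpha\pm\varepsilon\beta$. So $F_u^+$ is the face of $F_u$ minimizing $\sum_j(n+1-j)b_j$, and $F_u^-$ is the face maximizing it.

To minimize, we must take $y_j$ from every factor $y_j-y_i$ of $V_a$ and arrange the riggings increasingly within each level. Thus $F_u^+=\{\bp(R)\}$. To maximize, we must take $y_i$ from every factor and arrange the riggings decreasingly within each level. Write $j^*$ for the mirror image of $j$ among the indices of its level. Then $F_u^-$ is the single tuple with entries $(a_j,b_j^-)$, where
\[
 b_j^-=r_{j^*}+\sum_{i>j}\delta(a_i-a_j).
\]
Within a level, as many indices follow $j$ as precede $j^*$. Writing $(a_j,b_j)$ for the entries of $\bp(R)$, we obtain
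\[
 b_{j^*}-b_j^-=\sum_{a_i<a_j}\delta(a_j-a_i)-\sum_{a_i>a_j}\delta(a_i-a_j).
\]
The right side depends only on $a_j$, so the points $(a_j,b_j^-)$ are distinct. It is also exactly the displacement prescribed by $\sigma_{(0,1)}$. This proves the claim for $u=(0,1)$ and every $R$. By Lemma~\ref{lem:face}(c), we also see that the minimum of $\hgt_u$ on $\Pi_R$ is attained on $X_u^+$.

For a general primitive $u$, choose $g\in\mathrm{SL}_2(\ZZ)$ with $gu=(0,1)$. By Lemma~\ref{lem:minimal}(b), $gN_R=N_{R'}$ for some $R'$. Since $g$ preserves orientation, \eqref{eq:equivariance} shows that $gF_u^\pm$ are the faces $F^\pm_{(0,1)}$ of $N_{R'}$. The claim and the statement about the minimum of $\hgt_u$ follow from the case just treated.

The $X_u^\pm$ therefore satisfy condition (i) of Definition~\ref{def:orbit}. They satisfy (ii) because $F_u$ is constant on the arcs. So they form an orbit with start $X(R)$. Its points lie in $\Pi_R$ and attain the minimum on $\Pi_R$ of every rational linear functional, so their convex hull is $\Pi_R$.
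\end{proof}

\subsection{The involution}

\begin{theorem}\label{thm:involution}
For all $n$ and $m$, the map $\mathcal I$ is a well-defined involution on nonnegative rigged sequences, and
\[
 \area(\mathcal I(R))=\dinv(R),\qquad\dinv(\mathcal I(R))=\area(R).
\]
\end{theorem}

\begin{proof}
Let $\tau(a,b)=(b,a)$. By Lemma~\ref{lem:minimal}(b), $\tau N_R=N_{R'}$ for a unique $R'$, and $R\mapsto R'$ is an involution. It exchanges area and dinv, since these form the bidegree of $\theta_R$. By Lemma~\ref{lem:face}(c), $R$ is nonnegative exactly when $\Pi_R\subseteq\RR_{\ge0}^2$, so the involution preserves nonnegativity.

It remains to show that the rule of Section~1.2 produces $X(R')$. We have
\[
 \hgt_{(-\varepsilon,1)}(\tau p)=\hgt_{(-1,\varepsilon)}(p).
\]
By \eqref{eq:functional}, the face $F^+_{(0,1)}$ of $N_{R'}$ is therefore the image under $\tau$ of the face $F^-_{(-1,0)}$ of $N_R$. In terms of the orbit of $R$, this says that $X(R')=\tau X^-_{(-1,0)}$.

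The primitive vectors strictly between $(0,1)$ and $(-1,0)$ are the $(-c,d)$ with $c,d\ge1$ coprime, and their counterclockwise order is the increasing order of $c/d$. By Lemma~\ref{lem:orbit}, the configuration changes only at those with $c\le\area(R)$ and $d\le\dinv(R)$. These are the shears used to define $\mathcal I$.
\end{proof}

\begin{remark}
Computing $\mathcal I(R)$ takes at most $\area(R)\dinv(R)$ shears, and no shear is used twice. For $m=1$ every shear is trivial, and $\mathcal I$ just transposes $X(R)$.
\end{remark}

\section{Orbits in a polygon}

\subsection{Counting}

For a convex set $\Pi\subseteq\RR^2$, let $\cA_m[\Pi]$ be the space of elements of $\cA_m$ supported in $\Pi^n$.

\begin{theorem}\label{thm:polygon}
The $\theta_R$ whose orbits lie in $\Pi$ form a basis of $\cA_m[\Pi]$. The bidegree of $\theta_R$ is the weight of its orbit.
\end{theorem}

\begin{proof}
We have $N_R\subseteq\Pi^n$ if and only if $\Pi_R\subseteq\Pi$. Now apply Theorems~\ref{thm:basis} and~\ref{thm:orbit}.
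\end{proof}

For many polygons, one can tell whether an orbit lies inside without computing it.

\begin{lemma}\label{lem:slopes}
For every integer $e$, the range of the function $(\alpha,\beta)\mapsto\beta-e\alpha$ on $\Pi_R$ is
\[
 \Bigl[\,\min_i\,(r_i-ea_i),\ \max_i\,\bigl(r_i+\nu_i(a)-ea_i\bigr)\Bigr].
\]
\end{lemma}

\begin{proof}
Let $g_\pm(\alpha,\beta)=(\alpha,\pm(\beta-e\alpha))$. By Lemma~\ref{lem:minimal}(b), $g_\pm N_R=N_{R_\pm}$ for rigged sequences $R_\pm$. These have levels $a$, because $g_\pm$ fixes $x$-exponents. By Lemma~\ref{lem:face}(b), $\bp(R_\pm)$ is the initial exponent of $g_\pm(x^aV_aM_R)$.

Inverting all the $y_i$ multiplies $V_a$ by $\prod_iy_i^{-\nu_i(a)}$, up to sign. Also, $\nu_i(a)$ is constant on each level. Hence the riggings of $R_+$ are the numbers $r_i-ea_i$, and those of $R_-$ are the numbers $ea_i-\nu_i(a)-r_i$, reordered within each level. Apply Lemma~\ref{lem:face}(c) to $R_+$ and $R_-$.
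\end{proof}

\begin{definition}
A region \emph{has integer slopes} if it is of the form
\[
 \Pi=\{(\alpha,\beta):\alpha\in J,\ L(\alpha)\le\beta\le U(\alpha)\},
\]
where $J$ is a closed interval, $L$ is a maximum and $U$ is a minimum of finitely many affine functions with integer coefficients.
\end{definition}

\begin{definition}
Fix such a region and a weakly increasing integer sequence $a$ with entries in $J$. For each value $\alpha=a_i$, let $k_\alpha$ be its multiplicity in $a$, and define its \emph{vacancy} to be
\[
 v_\alpha=U(\alpha)-L(\alpha)-\nu_i(a).
\]
The sequence $a$ is \emph{admissible} if all its vacancies are nonnegative.
\end{definition}

We use the homogeneous Gaussian coefficient
\[
 \binom{k+v}{k}_{q,t}=\sum_{0\le s_1\le\cdots\le s_k\le v}q^{\,kv-\sum s_i}\,t^{\sum s_i}.
\]

\begin{corollary}\label{cor:formula}
Let $\Pi$ have integer slopes. The orbit of $R$ lies in $\Pi$ if and only if
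\begin{equation}\label{eq:bounds}
 a_i\in J\quad\text{and}\quad L(a_i)\le r_i\le U(a_i)-\nu_i(a)\qquad(1\le i\le n).
\end{equation}
Consequently, the Hilbert series of $\cA_m[\Pi]$ is
\[
 \sum_{a\ \mathrm{admissible}}q^{\sum a_i}\,t^{\,Q(a)+\sum L(a_i)}\prod_{\alpha}\binom{k_\alpha+v_\alpha}{k_\alpha}_{1,t},
\]
where $\alpha$ runs over the distinct entries of $a$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:face}(c) to $J$, and Lemma~\ref{lem:slopes} to each affine function defining $L$ or $U$. This gives \eqref{eq:bounds}. For fixed $a$, the numbers $r_i-L(\alpha)$ on level $\alpha$ form an arbitrary weakly increasing list of $k_\alpha$ integers in $[0,v_\alpha]$. The formula now follows from Theorem~\ref{thm:polygon}.
\end{proof}

\subsection{Strings}

\begin{definition}
A \emph{string} is a list of rigged sequences on which $(\area,\dinv)$ takes the successive values $(i,j),(i+1,j-1),\ldots,(j,i)$ for some $i\le j$.
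\end{definition}

\paragraph{The map $\operatorname{tilt}$.}
Given a nonnegative $R$, apply the shears in the definition of $\mathcal I$ only for the fractions $c/d\le1$. Then replace each point $(\alpha,\beta)$ by $(\alpha+\beta,\beta)$. Let $\operatorname{tilt}(R)$ be the rigged sequence of the result.

\begin{theorem}\label{thm:strings}
The map $\operatorname{tilt}$ is a bijection from the nonnegative rigged sequences to the rigged sequences $((a_i,s_i))_i$ satisfying $0\le s_i\le a_i-\nu_i(a)$ for all $i$. The Hilbert series of $A^m$ is
\begin{equation}\label{eq:strings}
 \sum_{R\ \mathrm{nonnegative}}q^{\area(R)}t^{\dinv(R)}
 =\sum_{a}(qt)^{Q(a)}\prod_\alpha\binom{k_\alpha+v_\alpha}{k_\alpha}_{q,t},
\end{equation}
where $v_{a_i}=a_i-\nu_i(a)$ and $a$ runs over the weakly increasing integer sequences for which all these numbers are nonnegative. The rigged sequences contributing to each summand have an explicit decomposition into strings.
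\end{theorem}

\begin{proof}
The map $g(\alpha,\beta)=(\alpha+\beta,\beta)$ lies in $\mathrm{SL}_2(\ZZ)$. It is therefore a bijection from orbits in $\RR_{\ge0}^2$ to orbits in the wedge $0\le\beta\le\alpha$. Since $g(-1,1)=(0,1)$, the image of the orbit of $R$ starts at $gX^+_{(-1,1)}$. By Lemma~\ref{lem:orbit}, this is the configuration used to define $\operatorname{tilt}(R)$. The wedge has integer slopes, with $L=0$ and $U(\alpha)=\alpha$, so \eqref{eq:bounds} gives the first statement.

Write $\operatorname{tilt}(R)=((a_i,s_i))_i$. Comparing weights gives $\area(R)+\dinv(R)=\sum a_i$ and $\dinv(R)=Q(a)+\sum s_i$. As $\sum_i\nu_i(a)=2Q(a)$, it follows that
\[
 \area(R)=Q(a)+\sum_i(v_{a_i}-s_i).
\]
This proves \eqref{eq:strings}.

For fixed $a$, the riggings on level $\alpha$ form a partition in a $k_\alpha\times v_\alpha$ box. O'Hara's construction~\cite{OHara90} splits the partitions in a $k\times v$ box into lists whose sizes are $i,i+1,\ldots,kv-i$ for various $i$. A product of two such lists is a rectangular array, and its nested hooks are again lists of consecutive sizes, symmetric about the sum of the two centers. Taking the product one level at a time gives the strings.
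\end{proof}

\begin{example}
For the sequence $R$ of Example~\ref{ex:turn}, the tilted configuration is $\{(1,0),(3,1),(4,4)\}$. So $\operatorname{tilt}(R)=((1,0),(3,1),(4,3))$. Here $Q(a)=1$ and the vacancies are $1,2,3$. Thus $R$ is one of the $24$ rigged sequences counted by
\[
 qt\,(q+t)(q^2+qt+t^2)(q^3+q^2t+qt^2+t^3).
\]
\end{example}

\begin{remark}\label{rem:dyck}
To pass to Dyck paths, one would like the submodule of $A^m$ generated by the invariants of positive degree to be spanned by a subset of the $\theta_R$. It is not. For $n=3$ and $m=1$, the minimal polynomials of bidegree $(2,1)$ are, up to scalars, the alternants of the monomial lists $(1,x,xy)$ and $(1,x^2,y)$. In this bidegree the submodule is spanned by their sum. So Theorems~\ref{thm:involution} and~\ref{thm:strings} do not yield a direct involution or a string formula for the $q,t$-Catalan polynomial itself.
\end{remark}

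\section{Hilbert schemes}

Let $S$ be a smooth projective toric surface over $\CC$, let $n\ge2$, and let $S^{[n]}$ be the Hilbert scheme of $n$ points on $S$. A torus-invariant divisor $D$ on $S$ has a polygon $\Pi_D$, possibly empty, whose lattice points index the monomials in $H^0(S,D)$. The line bundle $\cO_S(D)^{\boxtimes n}$ descends to $S^n/S_n$, and we write $D_n$ for its pullback to $S^{[n]}$. Let $\cO(1)$ be the determinant of the tautological bundle $\cO_S^{[n]}$. Its class is $-B/2$, where $B$ is the divisor of nonreduced subschemes. By Fogarty~\cite{Fogarty73}, every line bundle on $S^{[n]}$ is isomorphic to $D_n\otimes\cO(m)$ for some $D$ and some integer $m$.

\subsection{Sections}

The following translation is standard; compare~\cite{Cavey22}.

\begin{lemma}\label{lem:sections}
For $m\ge1$ we have $H^0(S^{[n]},D_n\otimes\cO(m))\cong\cA_m[\Pi_D]\otimes\CC$, compatibly with the torus action. For $m\le0$, the space of sections is the $n$th symmetric power of $H^0(S,D)$ if $m$ is even and the $n$th exterior power if $m$ is odd.
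\end{lemma}

\begin{proof}
Let $W\subseteq S^n$ consist of the tuples having at least $n-1$ distinct entries. Let $\widetilde W$ be its blowup along the diagonals, with exceptional divisor $E$. The quotient $\widetilde W/S_n$ is an open subset of the smooth variety $S^{[n]}$ whose complement has codimension at least two. The bundle $\cO(1)$ pulls back to $\cO(-E)$ twisted by the sign character.

Sections of $D_n\otimes\cO(m)$ are therefore the sections of $\cO_S(D)^{\boxtimes n}$ over $W$ that transform by $\sgn^m$ and vanish to order at least $m$ along the diagonals. They extend to $S^n$, because the complement of $W$ also has codimension at least two. So they are Laurent polynomials supported in $\Pi_D^n$. The order of vanishing along a diagonal may be tested on the open torus, where the condition reads $f\in I_{ij}^m$. For $m\le0$ this condition is empty.
\end{proof}

\begin{theorem}\label{thm:hilb}
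Let $S$ be any smooth projective toric surface, $D$ any torus-invariant divisor, and $m\ge1$. Then $H^0(S^{[n]},D_n\otimes\cO(m))$ has a basis of torus eigenvectors indexed by the orbits lying in $\Pi_D$. The weight of each eigenvector is the weight of its orbit.
\end{theorem}

\begin{proof}
Combine Lemma~\ref{lem:sections} with Theorem~\ref{thm:polygon}.
\end{proof}

\subsection{The plane and the Hirzebruch surfaces}

Every divisor class on the Hirzebruch surface of degree $e\ge0$ has a representative with polygon
\[
 \Pi_D=\{(\alpha,\beta):0\le\alpha\le c,\ 0\le\beta\le d+e\alpha\}
\]
for some integers $c$ and $d$. The case $e=0$ is $\PP^1\times\PP^1$. Taking $e=1$ and $d=0$ gives the polygon of $\cO_{\PP^2}(c)$. All these polygons have integer slopes.

\begin{corollary}\label{cor:hirzebruch}
For these surfaces and every $m\ge1$,
\[
 h^0\bigl(S^{[n]},D_n\otimes\cO(m)\bigr)=\sum_a\prod_\alpha\binom{k_\alpha+v_\alpha}{k_\alpha},
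 \qquad v_{a_i}=d+ea_i-\nu_i(a),
\]
where $a$ runs over the integer solutions of
\begin{equation}\label{eq:cone}
 0\le a_1\le\cdots\le a_n\le c,\qquad
 \sum_{j\ne i}\max(m-|a_i-a_j|,0)\le d+ea_i\quad(1\le i\le n).
\end{equation}
Some positive power of $D_n\otimes\cO(m)$ has a nonzero section if and only if \eqref{eq:cone} has a real solution.
\end{corollary}

\begin{proof}
The formula follows from Lemma~\ref{lem:sections} and Corollary~\ref{cor:formula} at $q=t=1$. The function $\delta$ is convex and piecewise linear on $[0,\infty)$, so \eqref{eq:cone} defines a rational polytope. If it is nonempty, it contains a rational point. Passing to the $k$th power of the line bundle multiplies $c$, $d$, $m$, and hence this polytope, by $k$. The last statement follows.
\end{proof}

Together with the case $m\le0$ of Lemma~\ref{lem:sections}, this determines the effective cone of $S^{[n]}$ for every $n$ and $e$.

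\begin{example}
On $\PP^1\times\PP^1$, take $n=3$ and $c=d=m=2$. There are three solutions of \eqref{eq:cone}.
\begin{center}
\begin{tabular}{ccc}
\toprule
$a$ & Vacancies of the distinct entries & Summand\\
\midrule
$(0,0,2)$ & $0,2$ & $3$\\
$(0,1,2)$ & $1,0,1$ & $4$\\
$(0,2,2)$ & $2,0$ & $3$\\
\bottomrule
\end{tabular}
\end{center}
So $h^0=10$. Three general points of a quadric surface span a plane, and these sections are the quadratic forms in the four coordinates of that plane.
\end{example}

\begin{example}
On $\PP^2$, take $n=7$, $c=12$, and $m=5$. The sequence $a=(0,5,6,9,12,12,12)$ has $\nu_i(a)=a_i$ for every $i$, so this line bundle has a nonzero section. The ratio $12/5$ is the known edge of the effective cone for seven points~\cite{Huizenga16}.
\end{example}

\subsection{Newton--Okounkov bodies}

Following~\cite{Cavey22}, the \emph{Newton--Okounkov body} $\Delta$ of $D_n\otimes\cO(m)$ is the closed convex hull of the points $\init(f)/k$, where $k\ge1$ and $f$ is a nonzero section of the $k$th power. Suppose that $\Pi_D$ has integer slopes. Cavey's upper bound for $\Delta$ is the polytope $\overline\Delta\subseteq(\RR^2)^n$ defined by $a_1\le\cdots\le a_n$, by $a_j\in J$, and by
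\[
 L(a_j)+\sum_{i<j}\delta(a_j-a_i)\ \le\ b_j\ \le\ U(a_j)-\sum_{i>j}\delta(a_i-a_j)\qquad(1\le j\le n).
\]

\begin{corollary}\label{cor:cavey}
Let $m\ge1$ and let $\Pi_D$ have integer slopes, as it does for $\PP^2$, $\PP^1\times\PP^1$, and every Hirzebruch surface in the coordinates above. The initial exponents of the nonzero sections of $D_n\otimes\cO(m)$ are exactly the lattice points of $\overline\Delta$ that satisfy $b_{j+1}\ge b_j+m$ whenever $a_{j+1}=a_j$. If the line bundle is big, then $\Delta=\overline\Delta$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:polygon} and Corollary~\ref{cor:formula}, the initial exponents are the $\bp(R)$ with $R$ satisfying \eqref{eq:bounds}. Substituting $r_j=b_j-\sum_{i<j}\delta(a_j-a_i)$ gives the first statement.

The polytope for the $k$th power is $k\overline\Delta$, so $\Delta\subseteq\overline\Delta$. If the line bundle is big, the number of lattice points of $k\overline\Delta$ grows like $k^{2n}$, and so $\overline\Delta$ has nonempty interior. A rational interior point has $a_1<\cdots<a_n$. By the first statement, some multiple of it by an integer $k\ge1$ is the initial exponent of a section of the $k$th power. Such points are dense in $\overline\Delta$, so $\overline\Delta\subseteq\Delta$.
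\end{proof}

\end{document}
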